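\documentclass[12pt,reqno]{amsart}

\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amssymb,amsfonts,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\curl}{curl}

\numberwithin{equation}{section}

\title[Point forces of arbitrary strength]{Point forces of arbitrary strength in the 3D Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

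\begin{document}

\begin{abstract}
We construct self-similar and steady solutions to the 3D Navier--Stokes equations driven by point forces of arbitrary strength. We also prove that steady axisymmetric jets decay like $1/|x|$ at every Reynolds number.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the forced Navier--Stokes equations
\begin{equation}\label{eq:NS}\tag{NS}
\left\{\begin{aligned}
&\p_t u-\Delta u+u\cdot\nabla u+\nabla p=f,\\
&\div u=0
\end{aligned}\right.
\end{equation}
in three dimensions. The most basic force is a \emph{point force} $f=b\,\delta_0$, $b\in\R^3$, which models a jet issuing from a thin pipe. It is left unchanged by the scaling
\begin{equation}\label{eq:scaling}
(u,p,f)(x,t)\mapsto(\ell u,\ell^2p,\ell^3f)(\ell x,\ell^2t),\qquad \ell>0,
\end{equation}
so that $|b|^{1/2}$ is a Reynolds number which is the same at all scales.

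For every $b$, Landau \cite{Landau} found an explicit steady solution $U^b$ in the whole space, homogeneous of degree $-1$. Once the problem is changed, for instance by adding a wall or a second force, or by switching the force on at $t=0$, the formula is lost. The existence results known to us then require $|b|$ to be small. The obstruction is easy to see. The solution has infinite Dirichlet integral near the force, and the energy estimate for $v=u-U^b$ contains the term $\int(v\cdot\nabla U^b)\cdot v$. Hardy's inequality absorbs this term only for small $|b|$, and localizing near the origin does not make it smaller.

A force switched on at $t=0$ in a fluid at rest produces the \emph{starting jet}, studied numerically and by formal methods in \cite{SozouPickering,Sozou,Cantwell}. The data of this problem are invariant under \eqref{eq:scaling}, so one looks for a forward self-similar solution
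\begin{equation}\label{eq:ansatz}
u(x,t)=\frac1{\sqrt t}\,U\Big(\frac{x}{\sqrt t}\Big),\qquad p(x,t)=\frac1t\,P\Big(\frac x{\sqrt t}\Big).
\end{equation}
In the variable $y=x/\sqrt t$, the profile solves the Leray equations with a Dirac source,
\begin{equation}\label{eq:LerayDirac}
\left\{\begin{aligned}
&-\Delta U-\tfrac12(U+y\cdot\nabla U)+U\cdot\nabla U+\nabla P=b\,\delta_0,\\
&\div U=0 .
\end{aligned}\right.
\end{equation}

Albritton, Guillod, Korobkov and Ren \cite{AGKR} recently met a related failure of the energy method when constructing large self-similar solutions in the plane. They overcame it with a one-sided bound on a self-similar Bernoulli pressure. We adapt their idea to point forces in three dimensions.

\subsection{Main results}

Our first question is the following.
\begin{quote}
\textbf{(Q1)} Does the starting jet exist at every Reynolds number?
\end{quote}
The answer is yes.

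\begin{theorem}\label{thm:jet}
For every $b\in\R^3$ there is a self-similar distributional solution $u\in C([0,\infty);L^2(\R^3))$ to \eqref{eq:NS} with $f=b\,\delta_0$ and $u(\cdot,0)=0$. Its profile is smooth in $\R^3\setminus\{0\}$ and satisfies
\begin{equation}\label{eq:jetbounds}
\sup_{R>0}\frac1R\int_{B_R}|U|^2\,dy\le C|b|,\qquad |U(y)|\le\frac{C(|b|)}{|y|\langle y\rangle^2},
\end{equation}
where the first constant is absolute. Moreover,
\begin{equation}\label{eq:dipole}
U(y)=\frac{3(b\cdot y)y-|y|^2b}{4\pi|y|^5}+O(|y|^{-4})\qquad\text{as }|y|\to\infty .
\end{equation}
\end{theorem}

We next turn to the steady equations
\begin{equation}\label{eq:SNS}
-\Delta u+u\cdot\nabla u+\nabla p=f,\qquad \div u=0 .
\end{equation}
\begin{quote}
\textbf{(Q2)} Can \eqref{eq:SNS} be solved for large point forces when there are several of them, or when the fluid is bounded by walls?
\end{quote}
We solve this problem for all configurations with an axis of symmetry.

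\begin{theorem}\label{thm:steady}
Let $\D\subset\R^3$ be an open set, bounded or not, which is invariant under rotations about the axis $\R e_3$. Let $x_1,\dots,x_N\in\D$ be distinct points of the axis, and let $F_1,\dots,F_N\in\R$ be arbitrary. Then \eqref{eq:SNS} with $f=\sum_jF_je_3\,\delta_{x_j}$ has a distributional solution $u\in L^2_{\rm loc}(\D)$ which is smooth away from the points $x_j$ and satisfies
\[
u(x)=O(|x-x_j|^{-1})\qquad\text{as }x\to x_j .
\]
It vanishes on $\p\D$ and at infinity, in the sense that $(1-\chi)u\in\dot H^1_0(\D)$ whenever $\chi\in C_c^\infty(\R^3)$ equals $1$ near $x_1,\dots,x_N$.
\end{theorem}

The proof passes through a question which goes back to Finn \cite{Finn}. Leray \cite{Leray} constructed, for data of any size, steady solutions with $\nabla u\in L^2$ and $u\in L^6$ near infinity. We call these \emph{$D$-solutions}.
\begin{quote}
\textbf{(Q3)} Do large $D$-solutions decay like $1/|x|$?
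\end{quote}
Throughout, a vector field is called \emph{axisymmetric} if it has the form $u_\rho(\rho,z)e_\rho+u_z(\rho,z)e_3$ in cylindrical coordinates $(\rho,\theta,z)$. Thus \emph{swirl is always excluded}, and the vorticity is a scalar multiple of $e_\theta$. We answer (Q3) for jets, by which we mean axisymmetric flows whose vorticity has one sign far from the origin.

\begin{theorem}\label{thm:decay}
Let $(u,p)$ be a smooth axisymmetric solution to \eqref{eq:SNS} with $f=0$ in $\{|x|>R_0\}$, such that $u\to0$ and $p\to0$ at infinity. Denote its momentum flux by
\begin{equation}\label{eq:flux}
b=\int_{S_R}\big((u\cdot n)u+pn-\p_nu\big)\,dS,\qquad R>R_0 .
\end{equation}
If $\curl u\cdot e_\theta$ does not change sign, then for every $k\ge0$
\begin{equation}\label{eq:decay}
\limsup_{|x|\to\infty}\big(|x|^{1+k}|\nabla^ku(x)|+|x|^2|p(x)|\big)\le C(k,|b|).
\end{equation}
\end{theorem}

No smallness and no initial rate of decay are assumed, and the bound depends on the solution only through $b$. The sign condition is necessary for $u$ to be asymptotic to a non-zero Landau solution, since $\rho^{-1}\curl U^b\cdot e_\theta$ never vanishes when $b$ is a non-zero multiple of $e_3$. It can also be guaranteed by the data. Call a force $f\in C_c^\infty(\R^3)$ \emph{admissible} if it is axisymmetric and $\curl f\cdot e_\theta\ge0$. An example is $f=\eta(\rho,z)e_3$ with $\p_\rho\eta\le0$.

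\begin{corollary}\label{cor:finn}
Let $f$ be an admissible force of any size. Then every axisymmetric $D$-solution to \eqref{eq:SNS} in $\R^3$ satisfies $u=O(|x|^{-1})$ at infinity.
\end{corollary}

Such a solution always exists, by Leray's construction in the axisymmetric class. We stress that Theorem~\ref{thm:decay} answers (Q3) only for jets. We also make no claim of uniqueness, and we do not prove that the leading terms of our solutions are Landau solutions.

\subsection{Strategy}

Everything rests on the first estimate in \eqref{eq:jetbounds}. It is invariant under scaling, and for elliptic systems such as \eqref{eq:LerayDirac} and \eqref{eq:SNS} in three dimensions, a local $L^2$ bound of any size implies a pointwise bound (Lemma~\ref{lem:local}).

Following \cite{AGKR}, we consider
\[
\Phi=\frac12|U|^2-\frac y2\cdot U+P .
\]
In \cite{AGKR}, the maximum principle bounds $\Phi$ from above by its values at infinity. This bound is then evaluated at a point where the unsigned term $-\frac y2\cdot U$ is positive, and the resulting control of $U$ starts a Leray--Schauder argument. Two ingredients of that proof are missing here. The maximum principle fails across a point force, and the pressure cannot be bounded by the Dirichlet integral, which is infinite.

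The upper bound nevertheless survives on a half-line. Take $b=Fe_3$ with $F>0$, and smooth the force so that it becomes admissible. The vorticity is then $\rho\zeta e_\theta$ with $\zeta\ge0$. On the axis behind the force, $\p_z\Phi=-2\zeta$, and so
\begin{equation}\label{eq:introPhi}
\Phi(-Re_3)\le0 .
\end{equation}
At these points the fluid moves towards the origin, so that $-\frac y2\cdot U$ is again positive.

Instead of estimating the pressure separately, we show that it combines with $\frac12|U|^2$ into a positive quadratic form in the vorticity, up to a term which involves only the force. If $\psi$ is the stream function, the result is
\begin{equation}\label{eq:introlower}
4\pi\Phi(-Re_3)\ge\frac12\int_{\R^3}\frac{\zeta\psi}{|y+Re_3|^3}\,dy-\int_{\R^3}f\cdot\frac{y+Re_3}{|y+Re_3|^3}\,dy .
\end{equation}
Here $\zeta\psi\ge0$ is a density for the kinetic energy, and the last integral is of size $F/R^2$. Comparing \eqref{eq:introPhi} with \eqref{eq:introlower} bounds the energy in $B_R$ by $CFR$.

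This proves Theorems~\ref{thm:jet} and~\ref{thm:decay}. In Theorem~\ref{thm:steady} the vorticity changes sign. However, vorticity of the wrong sign disappears when we zoom in at one of the forces, and Theorem~\ref{thm:decay} then rules out a concentration of energy there.

\subsection{Comparison with existing literature}

\subsubsection{Self-similar solutions and singular forces}
Without a force, large self-similar solutions were constructed in $\R^3$ by Jia and \v Sver\'ak \cite{JiaSverak} (see also \cite{KorobkovTsai,BradshawTsai}), and in $\R^2$ in \cite{AGKR,GuiLiuXie}. A modified Bernoulli function also appears in the high-dimensional work \cite{LaiZhangZheng}. In all of these, the profile is regular at the origin.

Small point forces are covered by the perturbation theories of Yamazaki \cite{Yamazaki} and of Cannone and Karch \cite{CannoneKarch}. The latter yields the starting jet for small $|b|$ and is the closest predecessor of Theorem~\ref{thm:jet}. Miura and Tsai \cite{MiuraTsai} showed that small point singularities of steady flows are of Landau type. Steady solutions for large $(-3)$-homogeneous forces have recently been found in all dimensions $n\ge4$ \cite{BGLWX,GLWX}. There the force is locally integrable and the problem reduces to the sphere.

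\subsubsection{Decay of steady flows}
For small data, the rate $1/|x|$ is due to Finn \cite{Finn}. The leading term was studied by Nazarov and Pileckas \cite{NazarovPileckas} and identified as $U^b$ by Korolev and \v Sver\'ak \cite{KorolevSverak}. For the large-data problem see \cite[Chapter~X]{Galdi}. \v Sver\'ak \cite{Sverak} proved that the $U^b$ are the only smooth $(-1)$-homogeneous solutions in $\R^3\setminus\{0\}$. To our knowledge it is open whether they are the only solutions bounded by $C/|x|$; see \cite{ShiZhang} for recent work. This is why we do not identify leading terms.

\subsubsection{Sources of the other ingredients}
The monotonicity of the Bernoulli pressure along curves of zero vorticity was used in the plane by Amick \cite{Amick}. Singular radial multipliers were combined with one-sided Bernoulli bounds by Frehse and R\r u\v zi\v cka \cite{FrehseRuzicka}. Lemma~\ref{lem:lamb} is a localized, one-sided form of the classical identity $\frac12\int|u|^2=\int u\cdot(x\times\curl u)$ found in Lamb \cite{Lamb}. For the Euler equations, a sign of the vorticity has been turned into a priori estimates or monotone quantities in \cite{LNX,ChoiJeong}, among others, and our symmetrization is in that spirit. The form of the Biot--Savart kernel which we use can be found in \cite{FengSverak}.

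\subsection{Notations}
We write $B_R(x)$ and $S_R(x)$ for balls and spheres, omit the center when it is the origin, and set $\langle y\rangle=(1+|y|^2)^{1/2}$. The letter $C$ is an absolute constant unless its dependence is indicated. Integrals in $dx$ or $dy$ are with respect to Lebesgue measure on $\R^3$. We fix a radial, radially non-increasing function $\eta\in C_c^\infty(B_1)$ of integral one, and put $\eta_\eps=\eps^{-3}\eta(\cdot/\eps)$. The force $F\eta_\eps e_3$ is admissible for $F\ge0$.

\section{Functional set-up}\label{sec:setup}

A smooth, axisymmetric, divergence-free field $U$ on $\R^3$ can be written in terms of scalar functions as
\[
U=\curl(\rho\varphi\,e_\theta),\qquad \Omega:=\curl U=\rho\zeta\,e_\theta,\qquad \psi:=\rho^2\varphi .
\]
We identify functions of $(\rho,z)$ with $O(4)$-invariant functions on $\R^5=\R^4\times\R$, where the Laplacian is $\Delta_5=\p_\rho^2+\frac3\rho\p_\rho+\p_z^2$. Then $\varphi$ and $\zeta$ are smooth on $\R^5$, and
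\begin{equation}\label{eq:axi}
\begin{gathered}
U_\rho=-\rho\,\p_z\varphi,\qquad U_z=2\varphi+\rho\,\p_\rho\varphi,\\
-\Delta_5\varphi=\zeta,\qquad \Omega\times U=\zeta\nabla\psi .
\end{gathered}
\end{equation}
We also have
\begin{equation}\label{eq:trivial}
|\varphi(y)|\le\max_{S_{|y|}}|U|,\qquad |\zeta|\le|\nabla\Omega| .
\end{equation}
Indeed, $2\pi|\psi(y)|$ is the absolute value of the flux through either of the two caps of $S_{|y|}$ bounded by the horizontal circle through $y$, and the smaller cap has area at most $2\pi\rho^2$. The second bound holds because $\rho^{-1}\p_\theta\Omega=-\zeta e_\rho$.

Let $\NN\xi$ be the Newtonian potential of $\xi$ in $\R^5$, whose kernel is $(8\pi^2|y|^3)^{-1}$. Let $U[\xi]$ be the field given by \eqref{eq:axi} with $\varphi=\NN\xi$. We say that a field $U$ as above is \emph{positive} if $\zeta\ge0$ and $U\to0$ at infinity.

\begin{lemma}\label{lem:kernel}
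If $U$ is positive, then $U=U[\zeta]$ and
\begin{equation}\label{eq:G}
\psi(y)=\int G(y,y')\zeta(y')\,dy',\qquad G(y,y')=\frac{\sqrt{\rho\rho'}}{4\pi^2}\,H\Big(\frac{d^2}{\rho\rho'}\Big),
\end{equation}
where $d^2=(\rho-\rho')^2+(z-z')^2$, and the function $H$ satisfies
\begin{equation}\label{eq:H}
0<H(s)\le Cs^{-1/4},\qquad 0<-H'(s)\le\frac3{2s}H(s).
\end{equation}
At every point $y_0$ of the axis,
\begin{equation}\label{eq:axis}
U_z(y_0)=\frac1{4\pi}\int\frac{\rho^2\zeta}{|y-y_0|^3}\,dy\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
The function $\varphi$ is superharmonic in $\R^5$ and tends to zero by \eqref{eq:trivial}. The Riesz decomposition theorem gives $\varphi=\NN\zeta$. Integrating the Newtonian kernel over the spheres of $\R^4$ gives \eqref{eq:axis}, as well as \eqref{eq:G} with
\[
H(s)=\int_0^\pi\frac{\sin^2\alpha}{(s+2-2\cos\alpha)^{3/2}}\,d\alpha .
\]
The denominator is at least $s^{1/4}(2-2\cos\alpha)^{5/4}$, which gives the first bound in \eqref{eq:H}. The second follows by differentiating under the integral.
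\end{proof}

Fix an admissible force $f$ supported in $B_a$, where $a\le\frac14$, and write
\[
\curl f=\rho g\,e_\theta,\qquad \M=\|f\|_{L^1(\R^3)} .
\]
Thus $g\in C_c^\infty(\R^5)$ and $g\ge0$. With the notation
\[
\LL_V=-\Delta_5+\Big(V-\frac y2\Big)\cdot\nabla ,
\]
the curl of the Leray equations with source $f$ is
\begin{equation}\label{eq:zeta}
\LL_U\zeta=\tfrac32\zeta+g .
\end{equation}
Let $X$ be the Banach space of continuous $O(4)$-invariant functions on $\R^5$ with finite norm
\[
\|\xi\|_X=\sup_y\,e^{|y|}|\xi(y)| .
\]
For $\xi\in X$, define $\K\xi$ as the solution, vanishing at infinity, of the linear equation
\begin{equation}\label{eq:K}
\LL_{U[\xi]}(\K\xi)=\tfrac32\max\{\xi,0\}+g .
\end{equation}
We shall solve \eqref{eq:zeta} by studying the family of equations
\begin{equation}\label{eq:fixed}
\zeta=\lambda\K\zeta,\qquad\lambda\in[0,1].
\end{equation}

\begin{proposition}\label{prop:K}
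The map $\K:X\to X$ is well defined, continuous and compact, and its values are non-negative functions.
\end{proposition}

\begin{proposition}\label{prop:apriori}
Let $\zeta\in X$ solve \eqref{eq:fixed}, and let $U=U[\zeta]$. Then $U$ is smooth, $\|\zeta\|_X\le C(f)$, and for all $k\ge0$ and $L\ge1$,
\begin{align}
\int_{B_R}|U|^2\,dy&\le C\M R&&\text{for }R\ge2a,\label{eq:ap1}\\
|\nabla^kU(y)|&\le C(k,L,\M)\,|y|^{-1-k}&&\text{for }2a\le|y|\le L,\label{eq:ap2}\\
0\le\zeta(y)&\le C(\M)\,e^{-|y|}&&\text{for }|y|\ge1 .\label{eq:ap3}
\end{align}
\end{proposition}

The first proposition is proved in Section~\ref{sec:K}, and the second in Sections~\ref{sec:apriori}--\ref{sec:bootstrap}. The point of \eqref{eq:ap1}--\eqref{eq:ap3} is that the constants involve only the $L^1$ norm of the force.

\begin{proof}[Proof of Theorem~\ref{thm:jet}]
After a rotation, $b=Fe_3$ with $F\ge0$. Take $f=F\eta_\eps e_3$ with $\eps\le\frac14$, so that $a=\eps$ and $\M=F$. By the two propositions and the Leray--Schauder theorem \cite[Theorem~11.3]{GT}, $\K$ has a fixed point $\zeta_\eps\ge0$. It solves \eqref{eq:zeta}, so $U_\eps=U[\zeta_\eps]$ solves \eqref{eq:LerayDirac} with $\delta_0$ replaced by $\eta_\eps$.

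Write \eqref{eq:zeta} as $-\Delta_5\zeta_\eps+\div((U_\eps-\frac y2)\zeta_\eps)=g$, with the divergence taken in $\R^3$. Multiply by $\rho^2$ and integrate over $\R^3$. The diffusion term vanishes, since $\pi\rho^2dy$ is Lebesgue measure on $\R^5$. The nonlinear term is a multiple of $\int(U_\eps\times\curl U_\eps)\cdot e_3\,dy$, which vanishes because the integrand is a divergence. Hence
\begin{equation}\label{eq:impulse}
\int\rho^2\zeta_\eps\,dy=\int\rho^2g\,dy=2F .
\end{equation}
Thus $\zeta_\eps$ has mass $2\pi F$ in $\R^5$. Expanding the Newtonian kernel and using \eqref{eq:ap3}, we find that
\[
\Big|\nabla^k\Big(\NN\zeta_\eps-\frac F{4\pi|y|^3}\Big)\Big|\le C(F)|y|^{-4-k},\qquad|y|\ge2,\quad k=0,1 .
\]
By \eqref{eq:axi}, $U_\eps$ satisfies \eqref{eq:dipole} uniformly in $\eps$.

By \eqref{eq:ap2}, a sequence $U_\eps$ with $\eps\to0$ converges smoothly on compact subsets of $\R^3\setminus\{0\}$ to a field $U$ satisfying \eqref{eq:jetbounds} and \eqref{eq:dipole}. Estimate \eqref{eq:ap1} prevents concentration at the origin, so the convergence is strong in $L^2(\R^3)$. We may therefore pass to the limit against solenoidal test fields. By de Rham's theorem, $U$ solves \eqref{eq:LerayDirac} for some distribution $P$. The field $u$ in \eqref{eq:ansatz} then solves \eqref{eq:NS}, and $\|u(t)\|_{L^2}=t^{1/4}\|U\|_{L^2}\to0$ as $t\to0$.
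\end{proof}

\section{Properties of \texorpdfstring{$\K$}{K}}\label{sec:K}

\begin{proof}[Proof of Proposition~\ref{prop:K}]
For $\xi\in X$ we have $\NN\xi\in C^1(\R^5)$ and
\[
|\NN\xi|+\langle y\rangle|\nabla\NN\xi|\le C\|\xi\|_X\langle y\rangle^{-3}.
\]
Hence $U[\xi]$ defines a continuous drift on $\R^5$, with
\begin{equation}\label{eq:Uxi}
|U[\xi]|\le C\|\xi\|_X\langle y\rangle^{-3}.
\end{equation}

Let $h\ge0$ be the right-hand side of \eqref{eq:K}. In each ball $B_n\subset\R^5$, the equation $\LL_{U[\xi]}\zeta_n=h$ has a solution in $W^{2,6}$ with zero boundary values \cite[Theorem~9.15]{GT}. By the maximum principle \cite[Theorem~9.1]{GT} and Lemma~\ref{lem:barrier} below, $0\le\zeta_n\le\|h\|_XW$. Interior estimates allow us to let $n\to\infty$. We obtain a solution $\K\xi\in W^{2,6}_{\rm loc}$ with
\begin{equation}\label{eq:Kgain}
0\le\K\xi\le C(f,\|\xi\|_X)\,\langle y\rangle^{-1}e^{-|y|}.
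\end{equation}
By the maximum principle, it is the only solution which tends to zero at infinity. In particular, it is $O(4)$-invariant.

If $\xi$ ranges over a bounded set of $X$, then $\K\xi$ is bounded in $W^{2,6}_{\rm loc}$, and hence precompact for locally uniform convergence. The extra factor $\langle y\rangle^{-1}$ in \eqref{eq:Kgain} makes it precompact in $X$. Finally, if $\xi_n\to\xi$ in $X$, then $U[\xi_n]\to U[\xi]$ uniformly by \eqref{eq:Uxi}. Every limit point of $\K\xi_n$ therefore solves \eqref{eq:K} and equals $\K\xi$. This proves continuity.
\end{proof}

\begin{lemma}\label{lem:barrier}
For every $M\ge0$ there is a radial function $W\in C^2(\R^5)$ such that
\[
0<W\le C(M)\langle y\rangle^{-1}e^{-|y|},
\]
and $\LL_VW\ge e^{-|y|}$ at every point where $|V|\le M$.
\end{lemma}

\begin{proof}
Let $\sigma$ solve $\sigma'+(\frac t2-M)\sigma=e^{-t}$ with $\sigma(0)=0$. Then
\begin{align*}
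0\le\sigma(t)&=\int_0^te^{-s+M(t-s)-(t^2-s^2)/4}\,ds\\
&\le e^{-t}\int_0^te^{(M+1-t/4)\tau}\,d\tau\le C(M)\langle t\rangle^{-1}e^{-t}.
\end{align*}
Set $W(y)=\int_{|y|}^\infty\sigma$. With $t=|y|$, we have
\[
\LL_VW=\sigma'+\frac4t\sigma+\Big(\frac t2-V\cdot\frac yt\Big)\sigma\ge e^{-t}.\qedhere
\]
\end{proof}

\section{A priori estimates from the Bernoulli pressure}\label{sec:apriori}

To treat the homotopy \eqref{eq:fixed} and the steady equations together, we consider
\begin{equation}\label{eq:general}
-\Delta U-\mu(U+y\cdot\nabla U)+\beta U+U\cdot\nabla U+\nabla P=f\qquad\text{in }\R^3,
\end{equation}
with constants $\mu,\beta\ge0$. In this section $f$ is smooth, but need not be admissible or compactly supported. The Bernoulli pressure of \eqref{eq:general} is
\[
\Phi=\tfrac12|U|^2-\mu\,y\cdot U+P .
\]
Since $U\cdot\nabla U=\frac12\nabla|U|^2+\Omega\times U$ and $U+y\cdot\nabla U=\nabla(y\cdot U)+\Omega\times y$, equation \eqref{eq:general} is the same as
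\begin{equation}\label{eq:gradPhi}
\nabla\Phi=-\Omega\times(U-\mu y)-\curl\Omega-\beta U+f .
\end{equation}
For $R>0$ we use the notation
\[
y_R=-Re_3,\qquad r=|y-y_R|,\qquad e_r=\frac{y-y_R}r,\qquad\p_r=e_r\cdot\nabla .
\]

\begin{proposition}\label{prop:morrey}
Let $U$ be a positive field which solves \eqref{eq:general}, with $\Phi\to0$ at infinity. Suppose that there are $R_0,A>0$ such that, for every $R\ge R_0$,
\begin{equation}\label{eq:hyp}
f(y_R)=0,\qquad \frac{f\cdot e_r}{r^2}\in L^1(\R^3),\qquad\int\frac{f\cdot e_r}{r^2}\,dy\le\frac A{R^2}.
\end{equation}
Then
\[
\int_{B_R}|U|^2\,dy\le CAR\qquad\text{for all }R\ge R_0 .
\]
\end{proposition}

The following three lemmas hold under these hypotheses, for every $R\ge R_0$.

\begin{lemma}[Upper bound behind the force]\label{lem:upper}
We have $\Phi(y_R)\le0$.
\end{lemma}

\begin{proof}
On the axis, $\Omega=0$ and $\curl\Omega=2\zeta e_3$. For $z\le-R_0$, \eqref{eq:gradPhi} and \eqref{eq:axis} therefore give
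\[
\p_z\Phi(ze_3)=-2\zeta-\beta U_z\le0 .
\]
The claim follows because $\Phi(ze_3)\to0$ as $z\to-\infty$.
\end{proof}

\begin{lemma}[Coercivity of the nonlinear term]\label{lem:lamb}
For every $L>0$,
\begin{equation}\label{eq:coercive}
\int_{\{r<L\}}\frac{(\Omega\times U)\cdot e_r}{r^2}\,dy\ge\frac12\int_{\{r<L\}}\frac{\zeta\psi}{r^3}\,dy .
\end{equation}
\end{lemma}

\begin{proof}
The operator $r\p_r=\rho\p_\rho+(z+R)\p_z$ generates dilations about $y_R$. Writing $r'=|y'-y_R|$, we have
\[
r\p_r\rho=\rho,\qquad r\p_rd^2=d^2+r^2-r'^2,\qquad r\p_r\Big(\frac{d^2}{\rho\rho'}\Big)=\frac{r^2-r'^2}{\rho\rho'} .
\]
Differentiating \eqref{eq:G}, we obtain
\begin{equation}\label{eq:Jrep}
r\p_r\psi-\frac12\psi=\int J(y,y')\zeta(y')\,dy',
\end{equation}
where
\[
J(y,y')=\frac{r^2-r'^2}{4\pi^2\sqrt{\rho\rho'}}\,H'\Big(\frac{d^2}{\rho\rho'}\Big).
\]
This kernel is antisymmetric in $(y,y')$. Since $H'<0$, it is non-negative when $r\le r'$.

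Let us check absolute convergence. By \eqref{eq:H} and $|r-r'|\le d$,
\[
|J|\le\frac32\,\frac{r+r'}{d}\,G .
\]
Fix $t>0$ and let $r<t$. If $r'\ge2t$, then $|J|\le\frac92G$, which is integrable against $\zeta(y')$ with integral at most $\frac92\psi(y)$. If $r'<2t$, then $|J|\le C(t)d^{-3/2}$, which is locally integrable in $(\rho',z')$. Thus $\int|J|\zeta(y')\,dy'$ is bounded on $\{r<t\}$. This justifies \eqref{eq:Jrep} and the use of Fubini's theorem below.

Multiply \eqref{eq:Jrep} by $\zeta(y)$ and integrate over $\{r<t\}$. The contribution of $\{r<t,\ r'<t\}$ vanishes by antisymmetry. Hence
\begin{align*}
m(t)&:=\int_{\{r<t\}}\zeta\Big(r\p_r\psi-\frac12\psi\Big)dy\\
&=\int_{\{r<t\}}\int_{\{r'>t\}}J(y,y')\zeta(y)\zeta(y')\,dy'dy\ge0 .
\end{align*}
Since $\psi=\rho^2\varphi$, we have $m(t)=O(t^5)$ as $t\to0$. By \eqref{eq:axi}, $(\Omega\times U)\cdot e_r=\zeta\p_r\psi$. The difference of the two sides of \eqref{eq:coercive} is therefore
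\[
\int_0^L\frac{m'(t)}{t^3}\,dt=\frac{m(L)}{L^3}+3\int_0^L\frac{m(t)}{t^4}\,dt\ge0.\qedhere
\]
\end{proof}

\begin{lemma}[Lower bound on the axis]\label{lem:lower}
We have
\begin{equation}\label{eq:lower}
4\pi\Phi(y_R)\ge\frac12\int\frac{\zeta\psi}{r^3}\,dy+4\pi\mu R\,U_z(y_R)-\int\frac{f\cdot e_r}{r^2}\,dy .
\end{equation}
\end{lemma}

\begin{proof}
Let $\bar\Phi(L)$ be the mean of $\Phi$ over $S_L(y_R)$. In polar coordinates about $y_R$,
\[
4\pi\big(\Phi(y_R)-\bar\Phi(L)\big)=-\int_{\{r<L\}}\frac{\p_r\Phi}{r^2}\,dy .
\]
We insert \eqref{eq:gradPhi}. The fields $\curl\Omega$ and $U$ have no flux through any sphere, so they do not contribute. As $y=y_R+re_r$, we have
\[
-(\Omega\times y)\cdot e_r=R\,(\Omega\times e_3)\cdot e_r=\frac{R\rho^2\zeta}r .
\]
It follows that
\[
4\pi\big(\Phi(y_R)-\bar\Phi(L)\big)=\int_{\{r<L\}}\Big(\frac{(\Omega\times U)\cdot e_r}{r^2}+\mu R\,\frac{\rho^2\zeta}{r^3}-\frac{f\cdot e_r}{r^2}\Big)dy .
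\]
Apply Lemma~\ref{lem:lamb} and let $L\to\infty$. Then $\bar\Phi(L)\to0$, and the two non-negative integrals converge monotonically. Together with \eqref{eq:axis}, this gives \eqref{eq:lower}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:morrey}]
Lemmas~\ref{lem:upper} and~\ref{lem:lower} give $\int\zeta\psi\,r^{-3}dy\le2AR^{-2}$. Since $r\le2R$ in $B_R$,
\begin{equation}\label{eq:zetapsi}
\int_{B_R}\zeta\psi\,dy\le16AR\qquad\text{for all }R\ge R_0 .
\end{equation}

Fix $R\ge R_0$. Let $\zeta_0$ be the restriction of $\zeta$ to $B_{2R}$, and for $k\ge1$ let $\zeta_k$ be its restriction to $B_{2^{k+1}R}\setminus B_{2^kR}$. Put $U_k=U[\zeta_k]$ and $\psi_k=\rho^2\NN\zeta_k$. Then $U=\sum_kU_k$, and $0\le\psi_k\le\psi$ because $\zeta\ge0$. An integration by parts and \eqref{eq:zetapsi} give
\[
\|U_k\|_{L^2(\R^3)}^2=\int\zeta_k\psi_k\,dy\le\int_{B_{2^{k+1}R}}\zeta\psi\,dy\le CA\,2^kR .
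\]
For $k\ge1$, the field $U_k$ has zero curl and divergence in $B_{2^kR}$, so it is harmonic there. By the mean value property,
\[
\|U_k\|_{L^2(B_R)}\le C\,2^{-3k/2}\|U_k\|_{L^2(\R^3)}\le C\,2^{-k}\sqrt{AR}.
\]
Summing over $k$ completes the proof.
\end{proof}

\section{Bootstrapping via elliptic estimates}\label{sec:bootstrap}

We now deduce Proposition~\ref{prop:apriori} from Proposition~\ref{prop:morrey}. The following local estimate is of a standard type. We give the proof because neither the pressure nor a smallness condition may appear in it.

\begin{lemma}\label{lem:local}
Let $u$ be smooth and divergence-free in $\overline{B_1}\subset\R^3$, and suppose that
\[
-\Delta u+(u+V)\cdot\nabla u+cu+\nabla p=h,
\]
where $V$ is an affine vector field and $c$ is a constant. If
\[
\|u\|_{L^2(B_1)}+\|V\|_{L^\infty(B_1)}+|c|+\|h\|_{C^k(B_1)}\le\Lambda,
\]
then $\|u\|_{C^k(B_{1/2})}\le C(k,\Lambda)$.
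\end{lemma}

\begin{proof}
Let $\frac34\le s<t\le1$. Choose a cut-off $\chi\in C_c^\infty(B_t;[0,1])$, equal to $1$ on $B_s$, with $|\nabla^j\chi|\le C(t-s)^{-j}$ for $j=1,2$. There is a vector potential $Z$ with $\curl Z=u$ in $B_t$ and $\|Z\|_{W^{1,3}(B_t)}\le C\|u\|_{L^3(B_t)}$; see \cite{CostabelMcIntosh}. Test the equation with $\curl(\chi Z)=\chi u+\nabla\chi\times Z$. The pressure drops out, and the nonlinear term becomes
\[
-\frac12\int|u|^2u\cdot\nabla\chi\,dx-\int u\otimes u:\nabla(\nabla\chi\times Z)\,dx .
\]
Consequently,
\[
\|\nabla u\|_{L^2(B_s)}^2\le\frac{C(\Lambda)}{(t-s)^2}\Big(\|u\|_{L^3(B_t)}^3+\big(1+\|\nabla u\|_{L^2(B_t)}\big)\|u\|_{L^3(B_t)}\Big).
\]
Since $\|u\|_{L^3}^2\le C\|u\|_{L^2}\|u\|_{H^1}$ on $B_t$, the large bracket is at most $C(\Lambda)(1+\|\nabla u\|_{L^2(B_t)}^{3/2})$. By Young's inequality,
\[
\|\nabla u\|_{L^2(B_s)}^2\le\frac12\|\nabla u\|_{L^2(B_t)}^2+\frac{C(\Lambda)}{(t-s)^8}.
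\]
The iteration lemma \cite[Chapter~V, Lemma~3.1]{Giaquinta} removes the first term on the right and gives $\|\nabla u\|_{L^2(B_{3/4})}\le C(\Lambda)$. Now $u\cdot\nabla u$ is bounded in $L^{3/2}(B_{3/4})$, and the usual bootstrap with interior estimates for the Stokes system \cite[Section~IV.4]{Galdi} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:apriori}]
We divide the proof into four steps.

\smallskip
\textbf{Step 1. Returning to the velocity.}
By Proposition~\ref{prop:K}, $\zeta\ge0$, and so
\begin{equation}\label{eq:zetalambda}
\LL_U\zeta=\lambda\big(\tfrac32\zeta+g\big).
\end{equation}
Elliptic regularity, applied alternately to $\zeta$ and $\NN\zeta$, shows that $\zeta$ and $U$ are smooth. Interior estimates on balls of radius $\langle y\rangle^{-1}$ show that all derivatives of $\zeta$ decay exponentially, and hence $\nabla^kU=O(|y|^{-3-k})$. At this stage the constants depend on the solution.

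Thus $U$ is positive. Equation \eqref{eq:zetalambda} is the curl of \eqref{eq:general} with
\[
\mu=\tfrac12,\qquad\beta=\tfrac32(1-\lambda),
\]
and with $\lambda f$ in place of $f$. Hence $U$ solves that system for some $P$. By \eqref{eq:gradPhi}, $\nabla\Phi=O(|y|^{-3})$. We normalize $P$ so that $\Phi$ and $P$ are $O(|y|^{-2})$.

\smallskip
\textbf{Step 2. Estimates on bounded sets.}
If $R\ge2a$, then $r\ge R/2$ on the support of $f$. So \eqref{eq:hyp} holds with $R_0=2a$ and $A=4\M$, and Proposition~\ref{prop:morrey} gives \eqref{eq:ap1}.

Let $2a\le|y|\le L$ and $\ell=|y|/2$. The field $x\mapsto\ell U(y+\ell x)$ solves an equation as in Lemma~\ref{lem:local}, with $h=0$ and coefficients bounded in terms of $L$. By \eqref{eq:ap1}, its norm in $L^2(B_1)$ is at most $C\M^{1/2}$. The lemma yields \eqref{eq:ap2}. Applying it once more, after rescaling $B_2$ to $B_1$, gives $\|U\|_{C^2(B_1)}\le C(f)$. By \eqref{eq:trivial},
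\begin{equation}\label{eq:zetalocal}
\sup_{B_1}\zeta\le C(f),\qquad\sup_{B_L\setminus B_1}\zeta\le C(L,\M).
\end{equation}

\smallskip
\textbf{Step 3. A bound on the velocity far away.}
Multiply the momentum equation by $U$ and integrate over $\{|y|>1\}$. This expresses
\[
\int_{\{|y|>1\}}\Big(|\nabla U|^2+\big(\tfrac14+\beta\big)|U|^2\Big)dy
\]
as an integral over $S_1$. Since $U$ has zero flux, only the oscillation of $P$ on $S_1$ enters, and this is controlled by the equation and \eqref{eq:ap2}. Hence
\begin{equation}\label{eq:H1}
\|U\|_{H^1(\{|y|>1\})}\le C(\M).
\end{equation}

In the same region,
\[
-\Delta\Omega+\Big(U-\frac y2\Big)\cdot\nabla\Omega=\Omega\cdot\nabla U+(1-\beta)\Omega .
\]
Test this with $\chi^2\Omega$, where $\chi$ is smooth, vanishes on $B_1$, and equals $1$ outside $B_2$. By \eqref{eq:ap2}, \eqref{eq:H1} and Ladyzhenskaya's inequality,
\[
\|\nabla(\chi\Omega)\|_{L^2}^2\le C(\M)\big(1+\|\chi\Omega\|_{L^4}^2\big)\le C(\M)\big(1+\|\nabla(\chi\Omega)\|_{L^2}^{3/2}\big).
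\]
Therefore $\Delta U=-\curl\Omega$ is bounded in $L^2(\{|y|>2\})$. Together with \eqref{eq:H1}, interior $H^2$ estimates on unit balls give a constant $M=M(\M)$ such that
\[
|U(y)|\le M\qquad\text{for }|y|\ge3 .
\]

\smallskip
\textbf{Step 4. Exponential decay.}
Let $W$ be the function of Lemma~\ref{lem:barrier} for this $M$, and let
\[
T=\sup_{|y|\ge3}e^{|y|}\zeta(y),
\]
which is finite because $\zeta\in X$. For $|y|\ge3$ we have $\LL_U\zeta\le\frac32Te^{-|y|}$. On $S_3$ we have $\zeta\le C(\M)W$, by \eqref{eq:zetalocal}. The maximum principle gives $\zeta\le(\frac32T+C(\M))W$ for $|y|\ge3$, and so
\[
e^{|y|}\zeta(y)\le C(\M)\,\frac{T+1}{|y|}\qquad\text{for }|y|\ge3.
\]
The right-hand side is at most $\frac12(T+1)$ outside a ball whose radius depends only on $\M$. Inside that ball we use \eqref{eq:zetalocal}. It follows that $T\le\frac12T+C(\M)$. With \eqref{eq:zetalocal}, this proves \eqref{eq:ap3} and the bound $\|\zeta\|_X\le C(f)$.
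\end{proof}

\section{Steady flows}\label{sec:steady}

We use the following classical fact \cite[Theorem~X.5.1]{Galdi}.
\begin{quote}
If $(u,p)$ is a smooth solution to \eqref{eq:SNS} with $f=0$ outside a ball, and $u\in L^6$ and $\nabla u\in L^2$ there, then $u$ and all its derivatives tend to zero at infinity, and $p$ tends to a constant.
\end{quote}
For an axisymmetric $D$-solution, \eqref{eq:trivial} then gives $\zeta\to0$ at infinity. If $\curl f=\rho g\,e_\theta$, the steady vorticity equation is
\begin{equation}\label{eq:steadyzeta}
-\Delta_5\zeta+u\cdot\nabla\zeta=g .
\end{equation}

\subsection{Decay of jets}

\begin{proof}[Proof of Theorem~\ref{thm:decay}]
The hypotheses, the conclusion and $|b|$ are invariant under scaling and under reflection in the plane $z=0$. So we may assume that $R_0=1$ and $\zeta\ge0$. In Steps~1 and~2, $C_u$ denotes a constant depending on the solution.

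\smallskip
\textbf{Step 1. Reduction to a positive field.}
Choose $\kappa$ so that $u-\kappa x/|x|^3$ has zero flux through spheres centered at the origin. This field has a stream function $\rho^2\varphi_0$ which vanishes on both halves of the axis. The function $\varphi_0$ is smooth outside the unit ball of $\R^5$, where $-\Delta_5\varphi_0=\zeta$. As in \eqref{eq:trivial}, it tends to zero at infinity.

Let $\chi\ge0$ be smooth and radial, equal to $0$ on $B_2$ and to $1$ outside $B_3$. Then $-\Delta_5(\chi\varphi_0)=\chi\zeta+h$ with $h\in C_c^\infty(\R^5)$. Let $v$ be the field given by \eqref{eq:axi} with $\varphi=\chi\varphi_0-\NN h$. It is smooth on $\R^3$, and $\curl v=\rho\chi\zeta\,e_\theta$. For $|x|\ge3$ we have $w:=u-v=\kappa x/|x|^3+U[h]$, so that
\begin{equation}\label{eq:w}
|w|+|x||\nabla w|\le\frac{C_u}{|x|^2},\qquad|w_\rho|\le\frac{C_u\,\rho}{|x|^3}.
\end{equation}
In particular, $v$ is positive.

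Put $q=\chi(p+\frac12|u|^2)-\frac12|v|^2$ and define
\[
\tilde f=-\Delta v+v\cdot\nabla v+\nabla q .
\]
Then $(v,q)$ solves \eqref{eq:general} with $\mu=\beta=0$ and the smooth force $\tilde f$. Its Bernoulli pressure tends to zero. For $|x|\ge3$, the pairs $(u,p)$ and $(v,q)$ have the same vorticity and the same Bernoulli pressure. Hence \eqref{eq:gradPhi} gives
\begin{equation}\label{eq:ftilde}
\tilde f=w\times\curl u=\rho\zeta\,(w_\rho e_3-w_ze_\rho)\qquad\text{for }|x|\ge3 .
\end{equation}
This expression vanishes on the axis.

\smallskip
\textbf{Step 2. The rate of decay.}
Let $R\ge6$ and $r=|x-y_R|$. By \eqref{eq:w}, \eqref{eq:ftilde} and $e_\rho\cdot e_r=\rho/r$, we have, for $|x|\ge3$,
\[
\frac{|\tilde f\cdot e_r|}{r^2}\le C_u\,\rho^2\zeta\Big(\frac1{|x|^3r^2}+\frac1{|x|^2r^3}\Big)\le\frac{C_u}{R^2}\,\rho^2\zeta\Big(\frac1{|x|^3}+\frac1{r^3}\Big).
\]
The second inequality holds because $\max\{|x|,r\}\ge R/2$. In $B_3$, the force is bounded and $r\ge R/2$. By \eqref{eq:axis},
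\[
\int\frac{|\tilde f\cdot e_r|}{r^2}\,dx\le\frac{C_u}{R^2}\big(1+v_z(0)+v_z(y_R)\big)\le\frac{C_u}{R^2}.
\]
Proposition~\ref{prop:morrey} gives $\int_{B_R}|v|^2dx\le C_uR$ for $R\ge6$. By \eqref{eq:w}, the same bound holds for $u$ on $B_R\setminus B_3$. Lemma~\ref{lem:local}, rescaled to the balls $B_{|x|/2}(x)$, now shows that
\begin{equation}\label{eq:rate}
\nabla^ku=O(|x|^{-1-k}),\qquad p=O(|x|^{-2}).
\end{equation}
The bound on $p$ comes from integrating $\nabla p=\Delta u-u\cdot\nabla u$ along rays from infinity.

\smallskip
\textbf{Step 3. The constant.}
By \eqref{eq:w}--\eqref{eq:rate}, $\tilde f=O(|x|^{-4})$. Thus $\tilde f$ is integrable, and
\[
\lim_{R\to\infty}R^2\int\frac{\tilde f\cdot e_r}{r^2}\,dx=\int\tilde f\cdot e_3\,dx .
\]
Indeed, dominated convergence applies on $\{r\ge R/2\}$, and the remaining region contributes $O(R^{-1})$. The integral of $\tilde f$ over $B_R$ is the momentum flux of $(v,q)$ through $S_R$. The integrands in \eqref{eq:flux} for $(u,p)$ and $(v,q)$ differ by $O(R^{-3})$, so $\int\tilde f\,dx=b$.

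We can therefore apply Proposition~\ref{prop:morrey} again, with $A=|b|+1$ and a sufficiently large $R_0$. For all large $R$,
\[
\int_{B_R\setminus B_3}|u|^2\,dx\le C(|b|+1)R .
\]
Repeating the end of Step~2 with this bound proves \eqref{eq:decay}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finn}]
The solution is smooth, and we may normalize $p$ to vanish at infinity. Since $g\ge0$ in \eqref{eq:steadyzeta} and $\zeta\to0$, the maximum principle in $\R^5$ gives $\zeta\ge0$. Hence Theorem~\ref{thm:decay} applies.
\end{proof}

\subsection{Point forces in a domain}

For a steady solution, denote the outward energy flux through a sphere by
\[
\E(u;x_0,s)=\int_{S_s(x_0)}\Big(\big(p+\tfrac12|u|^2\big)u\cdot n-u\cdot\p_nu\Big)dS .
\]
All the fields below have zero mass flux through the spheres considered, so the additive constant in $p$ plays no role. By \eqref{eq:decay}, there is a function $C_*$ such that every solution as in Theorem~\ref{thm:decay} satisfies
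\begin{equation}\label{eq:Cstar}
\limsup_{s\to\infty}s\,|\E(u;0,s)|\le C_*(|b|).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:steady}]
Fix $s_0>0$ so that the balls $B_{4s_0}(x_j)$ are disjoint and lie in $\D$. For $s\le s_0$, let
\[
\mathcal O_s=\R^3\setminus\bigcup_j\overline{B_s(x_j)}.
\]
In this proof, constants may depend on the data, but not on $\eps$ or $s$.

\smallskip
\textbf{Step 1. Approximation.}
For small $\eps$, let $f_\eps=\sum_jF_j\eta_\eps(\cdot-x_j)e_3$. The Galerkin method in the axisymmetric class gives a weak solution $u_\eps$ to \eqref{eq:SNS} in $\D\cap B_{1/\eps}$, with force $f_\eps$ and zero boundary values. (This class is the fixed-point set of the action of $O(2)$, and general test fields are handled by averaging over the group.) The solution is smooth in the interior and satisfies the energy equality. We extend it by zero. Then
\begin{equation}\label{eq:crude}
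\|\nabla u_\eps\|_{L^2}^2\le C\|f_\eps\|_{L^{6/5}}^2\le\frac{C_0}\eps .
\end{equation}

For $\eps\le s\le s_0$, subtracting the energy identities in the balls $B_s(x_j)$ from the global one gives
\begin{equation}\label{eq:Q}
Q_\eps(s):=s\int_{\mathcal O_s}|\nabla u_\eps|^2\,dx=s\sum_j\E(u_\eps;x_j,s).
\end{equation}
A function can be extended from $B_{2s}\setminus B_s$ to $B_{2s}$ with comparable Dirichlet integral. The Sobolev inequality therefore gives
\begin{equation}\label{eq:L6}
s\,\|u_\eps\|_{L^6(\mathcal O_s)}^2\le CQ_\eps(s).
\end{equation}

\smallskip
\textbf{Step 2. A uniform bound.}
We claim that
\begin{equation}\label{eq:Qbound}
Q_\eps(s)\le C\qquad\text{for }\eps\le s\le s_0 .
\end{equation}
Suppose instead that $Q_{\eps_n}(t_n)\to\infty$, with $\eps_n\le t_n\le s_0$. Fix
\[
K>C_0+\sum_jC_*(|F_j|).
\]
By \eqref{eq:crude}, $Q_{\eps_n}(\eps_n)<K$. For large $n$, let $s_n$ be the largest $s\in[\eps_n,t_n]$ such that $Q_{\eps_n}(s)=K$. Then
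\begin{equation}\label{eq:above}
Q_{\eps_n}(s)\ge K\qquad\text{for }s_n\le s\le t_n .
\end{equation}
Since $Q_\eps(s)/s$ is non-increasing, $t_n/s_n\ge Q_{\eps_n}(t_n)/K\to\infty$. In particular, $s_n\to0$.

For each $j$, consider the rescaled solutions
\[
v_n^j(x)=s_nu_{\eps_n}(x_j+s_nx),\qquad|x|<s_0/s_n .
\]
Their forces are supported in $B_1$ and have integral $F_je_3$. Outside $B_1$, their Dirichlet integrals and $L^6$ norms are bounded, by the choice of $s_n$ and \eqref{eq:L6}. By Lemma~\ref{lem:local}, a subsequence converges smoothly on compact subsets of $\{|x|>1\}$, together with suitably normalized pressures. The limit $v^j$ is an axisymmetric $D$-solution with momentum flux $F_je_3$.

We show that the vorticity of $v^j$ has one sign. Write $\zeta_n^j$ and $\zeta^j$ for the functions $\zeta$ associated with $v_n^j$ and $v^j$, and suppose that $F_j\ge0$. Fix $L>1$. For large $n$, the function $\zeta_n^j$ satisfies \eqref{eq:steadyzeta} with $g\ge0$ in the whole ball $B_L\subset\R^5$. Hence $\zeta_n^j\ge\min_{S_L}\zeta_n^j$ in $B_L$. In the limit,
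\[
\zeta^j(x)\ge\min_{S_L}\zeta^j\qquad\text{for }1<|x|<L .
\]
The right-hand side tends to zero as $L\to\infty$, so $\zeta^j\ge0$. If $F_j<0$, the same argument gives $\zeta^j\le0$.

Thus \eqref{eq:Cstar} applies to each $v^j$. On the other hand, for each fixed $L>1$, \eqref{eq:Q} and \eqref{eq:above} give
\[
K\le\lim_{n\to\infty}Q_{\eps_n}(Ls_n)=L\sum_j\E(v^j;0,L).
\]
Letting $L\to\infty$, we get $K\le\sum_jC_*(|F_j|)$. This contradicts the choice of $K$ and proves \eqref{eq:Qbound}.

\smallskip
\textbf{Step 3. Passing to the limit.}
By \eqref{eq:L6}, \eqref{eq:Qbound} and Lemma~\ref{lem:local},
\[
|u_\eps(x)|\le\frac C{|x-x_j|}\qquad\text{for }2\eps\le|x-x_j|\le s_0 .
\]
By \eqref{eq:crude} and the Sobolev inequality,
\[
\int_{B_{2\eps}(x_j)}|u_\eps|^2\,dx\le C\eps^2\|u_\eps\|_{L^6}^2\le C\eps .
\]
So $|u_\eps|^2$ does not concentrate at the points $x_j$. For each fixed $s$, the Dirichlet integrals and $L^6$ norms on $\mathcal O_s$ are bounded. By Rellich's theorem, a sequence $u_\eps$ with $\eps\to0$ converges strongly in $L^2_{\rm loc}(\R^3)$. By Lemma~\ref{lem:local}, it converges smoothly on compact subsets of $\D\setminus\{x_1,\dots,x_N\}$.

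The limit $u$ solves \eqref{eq:SNS} in distributions with $f=\sum_jF_je_3\delta_{x_j}$, and $u=O(|x-x_j|^{-1})$. Finally, for $\chi$ as in the theorem, $(1-\chi)u_\eps$ is bounded in $\dot H^1_0(\D)$. Hence its limit $(1-\chi)u$ belongs to this space.
\end{proof}

\end{document}
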